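\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cf}{{\rm cf}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\cl}[1]{\overline{#1}}

\title{On the spectrum of cardinalities of topologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the number $o(X)$ of open subsets of an infinite regular space satisfies $o(X)^{\aleph_0}=o(X)$. For Hausdorff spaces this may fail: relative to large cardinals, it is consistent that $o(X)=\aleph_{\omega_1+\omega}$ for some Hausdorff space $X$. This settles a problem of Hajnal and Juh\'asz. \newline
Le nombre $o(X)$ d'ouverts d'un espace r\'egulier infini v\'erifie $o(X)^{\aleph_0}=o(X)$. Pour les espaces s\'epar\'es, cette \'egalit\'e est ind\'ependante de ZFC, modulo de grands cardinaux.
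\end{abstract}

\maketitle

\section{introduction}

This paper deals with the possible sizes of a Hausdorff topology. We fix some terminology in order to state the problem:

\begin{definition}
\label{basic} The number of open sets. \newline
Let $X$ be a topological space and $\lambda$ an infinite cardinal.
\begin{enumerate}
\item[$(\aleph)$] $o(X)$ is the number of open (equivalently, closed) subsets of $X$.
\item[$(\beth)$] ${\rm Sp}_o(\lambda)$ is the set of values $o(X)$ for Hausdorff spaces $X$ of size at most $\lambda$.
\item[$(\gimel)$] An infinite cardinal $\theta$ is an $\omega$-power if $\theta^{\aleph_0}=\theta$.
\end{enumerate}
\end{definition}

De Groot asked whether $o(X)$ is a power of $2$ for every infinite Hausdorff space. Hajnal and Juh\'asz showed that this is independent of ZFC, see \cite{HJa} and \cite{HJb}. Their work left a weaker problem, discussed in \cite{Ju77} and in \cite[Chapter 4]{Ju80}: \emph{must $o(X)$ be an $\omega$-power?}

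The results known to us are all positive, under an additional assumption on the space or on the universe. Hereditarily paracompact spaces and topological groups are treated in \cite{Ju77} and \cite{Ju80}. Shelah \cite{Sh86} obtained the positive answer for the number of ideals of a Boolean algebra, and for Hausdorff spaces when $0^\sharp$ does not exist. In \cite{Sh94} he proved ZFC restrictions in the vicinity of strong limit cardinals of countable cofinality. Closest to our work is the following theorem of Hajnal and Juh\'asz, see \cite{Ju77}. If $X$ is an infinite Hausdorff space and $o(X)$ is not an $\omega$-power, then $o(X)\geq\lambda^{+\omega}$ for some $\lambda$ which satisfies
\begin{equation}
\tag{HJ}
\omega<\kappa=\cf(\lambda)<\lambda,\qquad \forall\tau<\lambda\ (\tau^\kappa<\lambda),\qquad \lambda^\kappa>\lambda^{+\omega}.
\end{equation}
So a counterexample requires a large failure of the singular cardinals hypothesis.

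We show that the answer depends on the separation axiom. For regular spaces it is positive in ZFC (Theorem \ref{mainreg}). For Hausdorff spaces a counterexample can be forced over every model of (HJ) (Theorem \ref{mainhaus}).

The counterexample has a parallel in the work of Garti, Magidor and Shelah \cite{GMS} on characters of ultrafilters. They assemble an ultrafilter on a singular cardinal $\lambda$ from small pieces. The size of a base is then dictated by a product of cardinals below $\lambda$, and not by $2^\lambda$. By varying the product they obtain prescribed values between $\lambda$ and $2^\lambda$, many of them in one model. A similar phenomenon occurs for topologies. Our space is assembled from $\omega_1$ levels, each of which has few closed sets. Apart from few exceptions, its closed sets are counted by the branches of a tree whose levels are coded in a product $\prod_{i<\omega_1}f(i)$. A suitable choice of $f$ makes the number of branches any prescribed cardinal between $\lambda$ and $\lambda^{\aleph_1}$, including those of countable cofinality.

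There is a difficulty which does not arise for ultrafilters. If $\theta$ many branches are closed, one expects the closures of countable unions of branches to give $\theta^{\aleph_0}$ closed sets. We prevent this by drawing the tree inside a hereditarily separable space in which every unbounded set is dense in a tail. The closure of infinitely many branches then contains a tail, and the identity of the branches is lost. Large hereditarily separable spaces were forced in \cite{HJa} and \cite{JS}, and ours is a variation on that theme. Refining such a space by an ideal is a classical source of non-regular examples.

The loss of regularity is unavoidable, and this is proved in Section 3. There we show that, up to an error which is confined to a small open set, the closed sets of a regular space fall into few families, each of which is counted by a full product of cardinals.

Regular spaces are assumed to be Hausdorff. In forcing, $p\leq q$ means that $q$ is the stronger condition. A tree may have many minimal nodes, and a \emph{branch} of a tree of height $\omega_1$ is a chain which meets every level. The \emph{trace} of a set $F$ on a set $S$ is $F\cap S$. We use freely that $o(Y)\leq o(Y\cup Z)\leq o(Y)\cdot o(Z)$ for subspaces $Y,Z$, and that $o$ of a topological sum is the product of the values of $o$ on the summands. We also need two classical theorems, see \cite{EHMR}. The first is the Erd\H{o}s--Rado relation $(2^{\aleph_1})^+\to(\omega)^2_{\aleph_1}$. The second is Hajnal's free set theorem: if $I$ is infinite, $\sigma<|I|$ and $\varphi:I\to[I]^{<\sigma}$, then there is $I'\subseteq I$ of size $|I|$ such that $x\notin\varphi(y)$ for all distinct $x,y\in I'$.

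\section{The spectrum of Hausdorff spaces}

We start with the choice of the product. The argument is of the kind used by Galvin and Hajnal \cite{GH}, and we claim no novelty for it.

\begin{claim}
\label{branches} Prescribing the number of branches. \newline
Suppose $\lambda^{\aleph_0}=\lambda$ and $2^{\aleph_1}\leq\theta\leq\lambda^{\aleph_1}$, where $\lambda$ is infinite. \newline
Then there is a tree of height $\omega_1$ and size at most $\lambda$ with exactly $\theta$ branches.
\end{claim}

\begin{proof}
Fix an injection $e:{}^{<\omega_1}\lambda\to\lambda$. For $h\in{}^{\omega_1}\lambda$ let $g_h(i)=e(h\rest i)$. If $h\neq h'$ then $g_h$ and $g_{h'}$ are eventually different. For ordinal valued functions on $\omega_1$, write $g<^*f$ if $g(i)<f(i)$ for all but countably many $i$. This relation is well founded. For $f:\omega_1\to\lambda+1$ put
\[
B(f)=\{h\in{}^{\omega_1}\lambda: g_h<^*f\}.
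\]
The constant function $\lambda$ satisfies $|B(f)|\geq\theta$. Let $f$ be $<^*$-minimal with this property. Thus $|B(g_h)|<\theta$ for every $h\in B(f)$.

Suppose $|B(f)|>\theta$. Apply Hajnal's theorem to the map $h\mapsto B(g_h)$ on $B(f)$. We get distinct $h_\xi$, for $\xi<(2^{\aleph_1})^+$, such that $g_{h_\xi}\not<^*g_{h_\zeta}$ whenever $\xi<\zeta$. These functions are eventually different, so we can color the pair $\xi<\zeta$ by some $i$ with $g_{h_\xi}(i)>g_{h_\zeta}(i)$. An infinite homogeneous set yields a decreasing sequence of ordinals. Hence $|B(f)|=\theta$.

For $k<\omega_1$ let $T_k$ consist of those $t\in{}^{<\omega_1}\lambda$ such that $e(t\rest i)<f(i)$ whenever $k\leq i\leq{\rm dom}(t)$. Every branch of $T_k$ is given by a member of $B(f)$, and every member of $B(f)$ gives a branch of some $T_k$. The disjoint sum of the trees $T_k$ is as required.
\end{proof}

A set of nodes is \emph{bounded} if the heights of its members are bounded in $\omega_1$.

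\begin{claim}
\label{split} Sets which are not covered by finitely many branches. \newline
Let $T$ be a tree of height $\omega_1$. Suppose $D\subseteq T$ is not covered by a bounded set together with finitely many branches. \newline
Then there are unbounded sets $D_n\subseteq D$, for $n<\omega$, such that every member of $D_n$ is incomparable with every member of $D_m$ whenever $n\neq m$.
\end{claim}

\begin{proof}
For $t\in T$ let $D^t=\{s\in D:t\leq s\}$. Let $N$ be the subtree of all $t$ for which $D^t$ is unbounded. If $N$ contains an infinite antichain $\{s_n:n<\omega\}$, take $D_n=D^{s_n}$.

Such an antichain exists if $N$ has infinitely many maximal chains. Indeed, suppose that $s_0,\dots,s_{n-1}$ have been chosen, and that infinitely many maximal chains omit all of them. On two of these chains pick nodes $s,s'$ which are high enough to be incomparable with each other and with $s_0,\dots,s_{n-1}$. No chain contains both $s$ and $s'$, so infinitely many of our chains omit one of them. Let this node be $s_n$.

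We may therefore assume that $N$ is a finite union of chains. Each chain is bounded or is contained in a branch, so $D\setminus N$ is unbounded. Choose $t_\alpha\in D\setminus N$ by recursion on $\alpha<\omega_1$, higher than all the members of the bounded set $\bigcup_{\xi<\alpha}D^{t_\xi}$. These nodes form an unbounded antichain. Divide it into $\omega$ unbounded parts.
\end{proof}

The tree will be placed inside a space of the following kind:

\begin{definition}
\label{scaffold} Scaffolds. \newline
A $\lambda$-scaffold is a Hausdorff space $Y$ with a map $\ell:Y\to\omega_1$ such that:
\begin{enumerate}
\item[$(\aleph)$] Each level $\ell^{-1}\{i\}$ has size $\lambda$ and is hereditarily separable.
\item[$(\beth)$] If $Z\subseteq Y$ and $\ell[Z]$ is unbounded, then there are a countable $Z_0\subseteq Z$ and $\delta<\omega_1$ such that $\cl{Z_0}\supseteq\{y:\ell(y)\geq\delta\}$.
\end{enumerate}
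\end{definition}

Notice that a scaffold is hereditarily separable. A set which meets only countably many levels is separable by $(\aleph)$, and $(\beth)$ reduces the general case to this one.

\begin{claim}
\label{cohen} Forcing a scaffold. \newline
Suppose $\aleph_1\leq\lambda\leq2^{\aleph_2}$. \newline
Then there is a zero-dimensional $\lambda$-scaffold after adding $2^{\aleph_1}$ Cohen reals.
\end{claim}

\begin{proof}
In the ground model fix $H\subseteq{}^{\omega_2}2$ of size $\lambda$. Let $Y=\omega_1\times H$ and $\ell(i,\eta)=i$. Put $E=\omega_1\times\omega_2$ and
\[
K=\{(j,\gamma,i,s): i\leq j<\omega_1,\ \gamma<\omega_2,\ s\in{}^\gamma2\}.
\]
We call $(j,\gamma,i,s)\in K$ an \emph{entry}, and $(j,\gamma)$ is its \emph{coordinate}. Note that $|K|=2^{\aleph_1}$. We force with finite partial functions from $K$ to $2$, and let $c:K\to2$ be the generic function. For $y=(i,\eta)\in Y$ define $\hat y:E\to2$ by
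\[
\hat y(j,\gamma)=\begin{cases}c(j,\gamma,i,\eta\rest\gamma)&\text{if }i\leq j,\\ 0&\text{if }j<i.\end{cases}
\]
At every coordinate $(j,\gamma)$ with $j$ and $\gamma$ sufficiently large, two given points of $Y$ read different entries. So $y\mapsto\hat y$ is injective, by genericity. Give $Y$ the topology induced from the product space ${}^E2$.

\medskip
\emph{Property $(\beth)$.} Choose $z_\alpha\in Z$ with $\ell(z_\alpha)\geq\alpha$, for $\alpha<\omega_1$, and fix a name for this sequence. For each $\alpha$ fix a countable maximal antichain which decides $z_\alpha$. There is a limit ordinal $\delta<\omega_1$ such that, for every $\alpha<\delta$, this antichain uses only entries with $j<\delta$, and all the possible values of $\ell(z_\alpha)$ are below $\delta$. Let $c_\delta$ be the restriction of $c$ to the entries with $j<\delta$. Then $\langle z_\alpha:\alpha<\delta\rangle\in V[c_\delta]$.

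Suppose $\ell(y)\geq\delta$ and $a\subseteq E$ is finite. Let $a'$ be the set of $(j,\gamma)\in a$ with $j\geq\delta$. Take $\alpha_0<\delta$ above the first components of the members of $a\setminus a'$. On $a\setminus a'$ the function $\hat y$ vanishes, and so does $\hat z_\alpha$ for every $\alpha\geq\alpha_0$. Now fix $\varepsilon:a'\to2$, and a condition $p$ in the remaining forcing over $V[c_\delta]$. For some $\alpha\in[\alpha_0,\delta)$, the level $\ell(z_\alpha)$ is not the third component of any entry in ${\rm dom}(p)$. So an extension of $p$ forces $\hat z_\alpha\rest a'=\varepsilon$. By genericity every $\varepsilon$ is realized in this way, in particular $\hat y\rest a'$. Hence $y$ is in the closure of $\{z_\alpha:\alpha<\delta\}$.

\medskip
\emph{Property $(\aleph)$.} Suppose that level $i$ is not hereditarily separable. It then contains a left-separated sequence of length $\omega_1$. So some condition $p$ forces that there are points $y_\alpha$ of level $i$ and finite sets $a_\alpha\subseteq[i,\omega_1)\times\omega_2$ with
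\begin{equation}
\label{left}
\hat y_\xi\rest a_\alpha\neq\hat y_\alpha\rest a_\alpha\qquad(\xi<\alpha<\omega_1).
\end{equation}
Choose $p_\alpha\geq p$ which decides $y_\alpha=(i,\eta_\alpha)$ and $a_\alpha$. Let $d_\alpha$ consist of $a_\alpha$ and of the coordinates of the entries in ${\rm dom}(p_\alpha)$. By adding entries whose coordinates lie in $d_\alpha$, we may assume that $p_\alpha$ forces $\hat y_\alpha\rest d_\alpha=\varepsilon_\alpha$. Thin out to an uncountable set of indices on which the conditions $p_\alpha$ are pairwise compatible and of the same size $k$, the sets $d_\alpha$ form a $\Delta$-system with root $d$, and $\varepsilon_\alpha\rest d$ is constant.

Say that two remaining indices $\xi<\alpha$ \emph{conflict} if ${\rm dom}(p_\alpha)$ contains an entry $(j,\gamma,i,s)$ with $s\subseteq\eta_\xi$ and $s\not\subseteq\eta_\alpha$. Some pair does not conflict. Otherwise, enumerate each ${\rm dom}(p_\alpha)$ in length $k$, and color a pair by the position of a witnessing entry. Ramsey's theorem gives $\alpha_0<\alpha_1<\cdots$ and sequences $s_n$, for $n\geq1$, such that $s_n\not\subseteq\eta_{\alpha_n}$ and $s_n\subseteq\eta_{\alpha_m}$ for all $m<n$. Pick $m\geq1$ with ${\rm dom}(s_m)\leq{\rm dom}(s_{m+1})$. Both sequences are initial segments of $\eta_{\alpha_0}$. Hence $s_m\subseteq s_{m+1}\subseteq\eta_{\alpha_m}$, which is impossible.

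Fix $\xi<\alpha$ which do not conflict. For $(j,\gamma)\in a_\alpha\setminus d$ consider the entry $(j,\gamma,i,\eta_\xi\rest\gamma)$. It is not in ${\rm dom}(p_\xi)$, since $(j,\gamma)\notin d_\xi$. If it is in ${\rm dom}(p_\alpha)$ then $\eta_\xi\rest\gamma=\eta_\alpha\rest\gamma$, so its value is $\varepsilon_\alpha(j,\gamma)$. Thus we can extend $p_\xi\cup p_\alpha$ by giving each of these entries the value $\varepsilon_\alpha(j,\gamma)$. Since $\varepsilon_\xi$ and $\varepsilon_\alpha$ agree on $d$, the resulting condition forces $\hat y_\xi\rest a_\alpha=\hat y_\alpha\rest a_\alpha$. This contradicts \eqref{left}.
\end{proof}

We now put the two ingredients together:

\begin{claim}
\label{count} From branches to open sets. \newline
Suppose $2^{\aleph_1}\leq\lambda=\lambda^{\aleph_0}$ and there is a $\lambda$-scaffold. \newline
Then every cardinal $\theta\in[\lambda,\lambda^{\aleph_1}]$ belongs to ${\rm Sp}_o(\lambda)$.
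\end{claim}

\begin{proof}
Let $Y$ be a $\lambda$-scaffold, and let $T$ be a tree with $\theta$ branches as in Claim \ref{branches}. We may assume that $T\subseteq Y$ and that $\ell(t)$ is the height of $t$. Let $\mathcal J$ be the ideal of subsets of $T$ which are covered by finitely many branches. Then $|\mathcal J|\leq\theta\cdot2^{\aleph_1}=\theta$. Let $X$ be the set $T$, with the topology generated by the base
\[
\{(U\cap T)\setminus C: U\text{ is open in }Y,\ C\in\mathcal J\}.
\]
This refines the subspace topology, so $X$ is Hausdorff. Every branch is closed in $X$, so $o(X)\geq\theta$.

For the opposite inequality let $F$ be closed in $X$. Put
\[
F^*=\{x\in T: U\cap F\notin\mathcal J\text{ for every }Y\text{-neighborhood }U\text{ of }x\}.
\]
Every basic $X$-neighborhood of a point of $F^*$ meets $F$, so $F^*\subseteq F$. Moreover, $F^*$ is closed in $T$ as a subspace of $Y$. By hereditary separability there are at most $\lambda^{\aleph_0}=\lambda$ possibilities for $F^*$.

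Let $D=F\setminus F^*$. Each $x\in D$ has a $Y$-neighborhood $U_x$ such that $U_x\cap D$ contains no infinite antichain. In particular, each level of $D$ is a discrete subspace of $Y$, and therefore countable. So bounded subsets of $D$ are countable.

Suppose that $D$ is not covered by a bounded set and finitely many branches, and take sets $D_n$ from Claim \ref{split}. By \ref{scaffold}$(\beth)$ there is $\delta<\omega_1$ such that every point of level at least $\delta$ belongs to the $Y$-closure of each $D_n$. Pick $x\in D$ of such a level. Then $U_x$ meets every $D_n$, so $U_x\cap D$ contains an infinite antichain, a contradiction.

Hence $D$ is the union of a countable set and a member of $\mathcal J$. This leaves at most $\theta$ possibilities for $D$, and so for $F=F^*\cup D$.
\end{proof}

\begin{theorem}
\label{mainhaus} The main theorem for Hausdorff spaces. \newline
Suppose $\omega<\kappa=\cf(\lambda)<\lambda$ and $\tau^\kappa<\lambda$ for every $\tau<\lambda$. Let $\chi=\lambda^\kappa$. \newline
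Then there is a forcing extension, in which all cardinals above $2^\kappa$ are preserved, such that ${\rm Sp}_o(\lambda)$ contains every cardinal in $[\lambda,\chi]$.
\end{theorem}

\begin{proof}
We force in three steps. The first is the collapse ${\rm Col}(\omega,{<}\kappa)$. It is $\kappa$-c.c. and has size $\kappa$. Afterwards $\kappa=\omega_1$, and $\tau^{\aleph_1}$ is at most the old value of $\tau^\kappa$. So $\tau^{\aleph_1}<\lambda$ for $\tau<\lambda$, and $\lambda^{\aleph_0}=\lambda$ since $\cf(\lambda)=\omega_1$.

The second step adds $\lambda$ Cohen subsets of $\omega_2$. It is $(2^{\aleph_1})^+$-c.c., adds no $\omega_1$-sequences of ordinals, and forces $2^{\aleph_2}\geq\lambda$.

The third step adds $2^{\aleph_1}$ Cohen reals. It keeps $2^{\aleph_1}<\lambda=\lambda^{\aleph_0}$, and by Claim \ref{cohen} it produces a $\lambda$-scaffold. The ground model functions from $\kappa$ to $\lambda$ show that $\lambda^{\aleph_1}\geq\chi$ in the final model. Now apply Claim \ref{count}.
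\end{proof}

\begin{corollary}
\label{cor} A consistent counterexample.
\begin{enumerate}
\item[$(a)$] The existence of an infinite Hausdorff space $X$ for which $o(X)$ is not an $\omega$-power is equiconsistent with the existence of a cardinal which satisfies {\rm(HJ)}.
\item[$(b)$] Relative to a supercompact cardinal, it is consistent that some Hausdorff space has exactly $\aleph_{\omega_1+\omega}$ open sets.
\end{enumerate}
\end{corollary}

\begin{proof}
One direction of $(a)$ is the theorem of Hajnal and Juh\'asz quoted in the introduction. For the other, Theorem \ref{mainhaus} gives a space with $o(X)=\lambda^{+\omega}$. This is not an $\omega$-power, by K\"onig's theorem.

Shelah \cite{Sh83} (see also \cite[Chapter 36]{Je}) proved from a supercompact cardinal that $\aleph_{\omega_1}$ can be a strong limit with $2^{\aleph_{\omega_1}}=\aleph_{\omega_1+\omega+1}$. Then $\lambda=\aleph_{\omega_1}$ satisfies (HJ). Our forcing collapses only boundedly many cardinals below $\lambda$, so $\lambda$ remains $\aleph_{\omega_1}$. This gives $(b)$.
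\end{proof}

By the theorem of Hajnal and Juh\'asz, the value in $(b)$ is the least possible for a counterexample. Observe also that our spaces refine a zero-dimensional Hausdorff topology, so any two of their points are separated by a clopen set.

\section{The spectrum of regular spaces}

We need two known facts of cardinal arithmetic, the second of which is due to Hajnal and to Shelah. The proofs are short, and we include them.

\begin{claim}
\label{arith} Products and powers.
\begin{enumerate}
\item[$(a)$] Let $\langle\nu_i:i\in I\rangle$ be cardinals, each at least $2$. Then $I$ can be partitioned into a finite set and finitely many infinite sets $J$, each of which satisfies $\prod_{i\in J}\nu_i=(\sup_{i\in J}\nu_i)^{|J|}$.
\item[$(b)$] If $\nu$ and $\rho_n$ are infinite and $\langle\nu^{\rho_n}:n<\omega\rangle$ is strictly increasing, then $2^{\rho_n}\geq\nu$ for all large $n$.
\end{enumerate}
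\end{claim}

\begin{proof}
$(a)$ We use induction on $\rho=|I|$, which we may assume to be infinite. Let $\tau$ be the least cardinal such that $|\{i:\nu_i>\tau\}|<\rho$, and let $J=\{i:\nu_i\leq\tau\}$. Then $|J|=\rho$, and for each $\tau'<\tau$ there are $\rho$ many $i\in J$ with $\nu_i>\tau'$. If $\nu_i=\tau$ for $\rho$ many $i$ then clearly $\prod_{i\in J}\nu_i=\tau^\rho$. Otherwise $\tau$ is a limit cardinal of cofinality at most $\rho$. A recursion of length $\rho$ then gives $\rho$ disjoint subsets of $J$, on each of which the supremum of the $\nu_i$ is $\tau$. So again the product is $\tau^\rho$. Apply the induction hypothesis to $I\setminus J$.

$(b)$ The $\rho_n$ increase, so suppose that $2^{\rho_n}<\nu$ for all $n$. The least $\beta$ with $\beta^{\rho_n}\geq\nu$ does not increase with $n$, so we may assume that it does not depend on $n$. This $\beta$ is infinite, and $\tau^{\rho_n}<\beta$ for every $\tau<\beta$. It follows (see \cite[Theorem 5.20]{Je}) that $\nu^{\rho_n}=\beta^{\rho_n}\in\{\beta,\beta^{\cf(\beta)}\}$ for every $n$, a contradiction.
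\end{proof}

From now until the end of the proof of Theorem \ref{mainreg} we assume that $X_0$ is an infinite regular space and that $\chi=o(X_0)$ is not an $\omega$-power. Let $\mu\leq\chi$ be the least cardinal with $\mu^{\aleph_0}>\chi$. Since $X_0$ has an infinite discrete subspace, $2^{\aleph_0}\leq\chi$. Every $\omega$-power which is at most $\chi$ is below $\mu$. Hence $\nu^{\aleph_0}<\mu$ for every $\nu<\mu$, and consequently $\cf(\mu)=\omega$. Fix an increasing sequence $\langle\mu_n:n<\omega\rangle$ of regular cardinals with limit $\mu$. Its product is $\mu^{\aleph_0}$.

Call a subspace $Y\subseteq X_0$ \emph{small} if $o(Y)<\mu$, and \emph{large} otherwise. The small subspaces form a proper ideal. The first step is to pass to a large subspace which cannot be split. Reductions to locally small spaces go back to \cite{HJb} and \cite{Sh86}.

\begin{claim}
\label{subspace} Choosing a subspace. \newline
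There are a large $X\subseteq X_0$ and an $\omega$-power $\nu<\mu$ with the following properties, where $w$ is the weight of $X$.
\begin{enumerate}
\item[$(a)$] Every subspace of $X$ of weight less than $w$ is small.
\item[$(b)$] $X$ has a base $\mathcal B$ of size $w\leq\nu$ such that $o(U)\leq\nu$ for all $U\in\mathcal B$.
\item[$(c)$] If $S$ is open in $X$ and $X\setminus S$ is large, then the small closed subsets of $X$ have at most $\nu$ traces on $S$.
\end{enumerate}
\end{claim}

\begin{proof}
We work inside a large subspace of minimal weight. Then $(a)$ holds for each of its large subspaces. We show first that one of them, say $Y$, satisfies the following for some infinite $\nu<\mu$:
\begin{itemize}
\item[$(*)$] For every $R$ closed in $Y$, there are at most $\nu$ sets of the form $F\setminus R$ with $F$ closed in $Y$ and $R\setminus F$ large.
\end{itemize}

Suppose not. We define large sets $Y_s$ for $s\in\bigcup_n\prod_{m<n}\mu_m$, starting with any large $Y_\emptyset$. Given $Y_s$, where $s$ has length $n$, choose sets $R_s$ and $F_{s^\frown\xi}$ ($\xi<\mu_n$) which are closed in $Y_s$, so that the sets $F_{s^\frown\xi}\setminus R_s$ are distinct and each $Y_{s^\frown\xi}=R_s\setminus F_{s^\frown\xi}$ is large. For $h\in\prod_n\mu_n$ let $C_h$ be the closure in $X_0$ of $\bigcup_nF_{h\rest(n+1)}$. If $s=h\rest n$ then
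\[
C_h\cap(Y_s\setminus R_s)=F_{h\rest(n+1)}\setminus R_s.
\]
Indeed, the closures of the finitely many earlier terms miss $Y_s$, and all the later terms are contained in $R_s$, which is closed in $Y_s$. So $h$ can be recovered from $C_h$, one value at a time. This gives $\chi\geq\mu^{\aleph_0}$, a contradiction.

Property $(*)$ passes to subspaces of $Y$, as one sees by replacing $R$ and $F$ with their closures in $Y$. It implies $(c)$, by taking $R$ to be the complement of $S$.

Suppose $U$ is open in $Y$ and $Y\setminus\cl U$ is large. Apply $(*)$ to $R=Y\setminus U$ and to the closures of the relatively closed subsets of $U$. We obtain $o(U)\leq\nu$. Any two points of $Y$ have neighborhoods with disjoint closures, and the complement of one of these closures is large. Hence every point, with at most one exception, has an open neighborhood $U$ with $o(U)\leq\nu$. Remove the exceptional point, if there is one, and call the remaining space $X$.

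If $|X|>\nu$, then a union of $\nu^+$ such neighborhoods gives an open set $S$ of size exactly $\nu^+$. The singletons have $\nu^+$ traces on $S$, so $X\setminus S$ is small by $(c)$. In any case, therefore, $|X|<\mu$. Increase $\nu$ to an $\omega$-power with $|X|\leq\nu<\mu$. Then $w\leq|X|\cdot\nu=\nu$, and $(b)$ follows.
\end{proof}

Fix $X,\nu,w$ and $\mathcal B$ as in the claim. All closures are henceforth taken in $X$.

\begin{claim}
\label{sums} A uniform bound for sums. \newline
There is a cardinal $\pi$ with $\nu\leq\pi<\mu$ such that $o(Z)\leq\pi$ whenever $Z\subseteq X$ is a topological sum of spaces $Z_i$ with $o(Z_i)\leq\nu$.
\end{claim}

\begin{proof}
Let $\Pi$ be the set of cardinals $\tau^\rho\leq\chi$, where $2\leq\tau\leq\nu$ and $\rho$ is the size of an infinite discrete subspace of $X$. These are $\omega$-powers, so they are below $\mu$. By \ref{arith}$(a)$, each $o(Z)$ is a finite product of members of $\Pi$ and of cardinals which are at most $\nu$. So it suffices to show that $\Pi$ is bounded in $\mu$.

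Otherwise there is a strictly increasing sequence of members $\tau_n^{\rho_n}>\nu$ of $\Pi$ with limit $\mu$. Necessarily $\tau_n^{\rho_n}=\nu^{\rho_n}$, so the $\rho_n$ are strictly increasing. By \ref{arith}$(b)$ we may assume that $\nu^{\rho_n}=2^{\rho_n}$ for every $n$. Let $D_n$ be a discrete subspace of size $\rho_n$, and let $D=\bigcup_nD_n$. Since $\nu<2^{\rho_0}$, a member of $\mathcal B$ contains fewer than $\rho_0$ points of each $D_n$, hence at most $\rho_0$ points of $D$. Assign to each point of $D$ the trace on $D$ of one of its basic neighborhoods. As $\rho_0^+<|D|$, Hajnal's theorem gives a discrete subspace of size $|D|$. Thus $\chi\geq2^{|D|}=\prod_n2^{\rho_n}=\mu^{\aleph_0}$, a contradiction.
\end{proof}

We shall cut each closed set into finitely many sums. Regularity supplies pairs of nested neighborhoods which record how the summands are separated.

\begin{definition}
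\label{blocks} Frames and blocks. \newline
Let $\rho$ and $\tau$ be infinite cardinals.
\begin{enumerate}
\item[$(\aleph)$] A $\rho$-frame is a sequence $\mathbf u=\langle(U_l,W_l):l<\rho\rangle$ of pairs from $\mathcal B$ with $\cl{U_l}\subseteq W_l$.
\item[$(\beth)$] The difference of two $\rho$-frames $\mathbf u,\mathbf u'$ is the open set
\[
S(\mathbf u,\mathbf u')=\bigcup_{l<\rho}\big[(U_l\setminus\cl{U'_l})\cup(U'_l\setminus\cl{U_l})\cup(W_l\setminus\cl{W'_l})\cup(W'_l\setminus\cl{W_l})\big].
\]
\item[$(\gimel)$] A block of type $(\rho,\tau)$ is a set $A\subseteq X$, given together with a $\rho$-frame $\mathbf u$, a map $g:\rho\to\rho$ and sets $Z_j\in\mathcal B$ for $j\in{\rm ran}(g)$, such that:
\begin{enumerate}
\item $A\subseteq\bigcup_{l<\rho}U_l$, and $\cl{W_l}\subseteq Z_{g(l)}$ for every $l<\rho$,
\item the sets $A\cap Z_j$ are pairwise disjoint,
\item $o(A)=\tau=\tau^\rho$.
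\end{enumerate}
\item[$(\daleth)$] The block is light if $\tau<w$, and heavy otherwise.
\end{enumerate}
\end{definition}

A block is the topological sum of the sets $A\cap Z_j$, so $2^\rho\leq\tau\leq\pi$. The closure of a light block is small. Indeed, the regular open subsets of $\cl A$ form a base for $\cl A$, and they are determined by their traces on $A$. So the weight of $\cl A$ is at most $\tau<w$, and \ref{subspace}$(a)$ applies.

\begin{claim}
\label{tubes} Blocks near a given frame. \newline
Fix a $\rho$-frame $\mathbf u'$, a map $g:\rho\to\rho$ and an open set $S$. Let $\mathcal A$ be the family of all blocks whose map is $g$ and whose frame $\mathbf u$ satisfies $S(\mathbf u,\mathbf u')\subseteq S$. \newline
Then $|\{\cl A:A\in\mathcal A\}|\leq\pi\cdot o(S)$.
\end{claim}

\begin{proof}
We may assume that $\mathcal A\neq\emptyset$. For $j\in{\rm ran}(g)$ let $W^*_j=\bigcup\{W'_l:g(l)=j\}$. Consider any $A\in\mathcal A$, with its frame $\mathbf u$ and its sets $Z_j$. Since $W'_l\setminus S\subseteq\cl{W_l}$, we have
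\begin{equation}
\label{inside}
W^*_j\setminus S\subseteq Z_j.
\end{equation}
Let $x\in A\setminus S$, and pick $l$ with $x\in U_l$. Then $x\in\cl{U'_l}\subseteq W^*_{g(l)}$. By \eqref{inside} and the disjointness of the sets $A\cap Z_j$, the point $x$ belongs to no other $W^*_j$.

Let $Z=\bigcup\{A\setminus S:A\in\mathcal A\}$. We have shown that the open sets $W^*_j$, which do not depend on $A$, induce a partition of $Z$. Using \eqref{inside} for one fixed block we see that $o(Z\cap W^*_j)\leq\nu$. Hence $o(Z)\leq\pi$ by Claim \ref{sums}. Finally $A\subseteq Z\cup S$, so $\cl A$ is the closure of $(\cl A\cap Z)\cup(\cl A\cap S)$. There are at most $o(Z)\cdot o(S)$ such sets.
\end{proof}

Let $\mathcal I$ be the family of open subsets of $X$ with large complement.

\begin{claim}
\label{decomp} Decomposing the closed sets.
\begin{enumerate}
\item[$(a)$] There is a family $\mathcal K$ of at most $\pi$ closed sets such that every closed set has the form $K\cup E$, where $K\in\mathcal K$ and $E$ is a finite union of closures of light blocks.
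\item[$(b)$] $o(S)\leq\pi$ for every $S\in\mathcal I$, and $|\mathcal I|\leq\pi$.
\end{enumerate}
\end{claim}

\begin{proof}
$(a)$ If a heavy block has type $(\rho,\tau)$ then $w^\rho\leq\tau^\rho=\tau\leq\pi$. So at most $\pi$ pairs $(\mathbf u,g)$ occur in heavy blocks. By Claim \ref{tubes}, with $\mathbf u'=\mathbf u$ and $S=\emptyset$, the heavy blocks have at most $\pi$ closures. There are at most $\nu$ closures of subsets of members of $\mathcal B$. Let $\mathcal K$ be the family of finite unions of closed sets of these two kinds.

Let $F$ be closed. Choose a maximal family of sets $Z_j\in\mathcal B$ whose traces on $F$ are nonempty and pairwise disjoint. Next choose a maximal family $\{U_l:l\in L\}\subseteq\mathcal B$ such that the sets $P_l=F\cap U_l$ are nonempty and pairwise disjoint, and such that for each $l$ there are $W_l\in\mathcal B$ and an index $g(l)$ with
\[
\cl{U_l}\subseteq W_l\subseteq\cl{W_l}\subseteq Z_{g(l)}.
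\]
By regularity and maximality, $\bigcup_{l\in L}P_l$ is dense in $F$. Apply \ref{arith}$(a)$ to $\langle o(P_l):l\in L\rangle$. If $J$ is one of the infinite pieces, then $A=\bigcup_{l\in J}P_l$ is a topological sum and $o(A)^{|J|}=o(A)$. So $A$ is a block, after reindexing. Thus $F$ is the union of the closures of finitely many blocks and finitely many sets $P_l$, as required.

$(b)$ The sets $E$ in $(a)$ are small. So for $S\in\mathcal I$ we get $o(S)\leq\pi\cdot\nu=\pi$ from \ref{subspace}$(c)$. Now write $X\setminus S=K\cup E$ as in $(a)$. Then $S\subseteq X\setminus K\subseteq S\cup E$. The last set is small, so $K$ is large and $X\setminus K\in\mathcal I$. Hence every member of $\mathcal I$ is an open subset of one of at most $\pi$ members of $\mathcal I$. It follows that $|\mathcal I|\leq\pi$.
\end{proof}

It remains to count the light blocks. They may have too many frames for a direct application of Claim \ref{tubes}. However, if there are many light blocks, then they themselves show that there are few frames modulo $\mathcal I$.

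\begin{theorem}
\label{mainreg} The main theorem for regular spaces. \newline
The number of open subsets of an infinite regular space is an $\omega$-power.
\end{theorem}

\begin{proof}
We derive a contradiction from our standing assumption. By discarding finitely many terms we may assume that $\mu_0>\pi^+$. Since $X$ is large, \ref{decomp}$(a)$ shows that the light blocks have at least $\mu$ closures. They have at most $\nu$ types. So for each $n$ there is a type $(\rho_n,\tau_n)$, with $\tau_n<w$, such that the family $\mathcal E_n$ of closures of blocks of this type has size at least $\mu_n$. Fix $m$ for which $\rho=\rho_m$ is minimal. Then
\begin{equation}
\label{few}
\tau_n^{\rho}=\tau_n\leq\nu\qquad\text{for every }n<\omega.
\end{equation}

We claim that among any $\nu^+$ many $\rho$-frames there are two whose difference belongs to $\mathcal I$. Suppose $\mathcal U$ is a counterexample of size $\nu^+$. For each pair $p=\{\mathbf u,\mathbf u'\}$ from $\mathcal U$, the closed set $R_p=X\setminus S(\mathbf u,\mathbf u')$ is small. Pick $n(p)$ with $o(R_p)<\mu_{n(p)}$. As $\mu_n$ is regular and above $\nu^+$, fewer than $\mu_n$ closed sets are contained in some $R_p$ with $n(p)=n$. So we can choose a block $A_n$ of type $(\rho_n,\tau_n)$ such that
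\[
\cl{A_n}\not\subseteq R_p\qquad\text{whenever }n(p)=n.
\]
Associate with each $\mathbf u\in\mathcal U$ the array $\langle(U_l\cap A_n,W_l\cap A_n):l<\rho,\ n<\omega\rangle$. By \eqref{few} there are at most $\nu^{\aleph_0}=\nu$ such arrays. Let $p=\{\mathbf u,\mathbf u'\}$ be a pair with the same array. Then $S(\mathbf u,\mathbf u')$ is disjoint from every $A_n$. In particular $\cl{A_{n(p)}}\subseteq R_p$, contrary to our choice. This proves the claim.

Let $\mathcal M$ be a maximal set of $\rho$-frames in which no two distinct members have their difference in $\mathcal I$. We have just seen that $|\mathcal M|\leq\nu$. For every $\rho$-frame $\mathbf u$ there is $\mathbf u'\in\mathcal M$ with $S(\mathbf u,\mathbf u')\in\mathcal I$ (if $\mathbf u\in\mathcal M$, take $\mathbf u'=\mathbf u$). Hence each block of type $(\rho_m,\tau_m)$ belongs to one of the families of Claim \ref{tubes}, for some $\mathbf u'\in\mathcal M$, $g:\rho\to\rho$ and $S\in\mathcal I$. By \ref{decomp}$(b)$ there are at most $\nu\cdot2^\rho\cdot\pi=\pi$ such families, and each of them contributes at most $\pi$ closures. So $|\mathcal E_m|\leq\pi<\mu_m$, a contradiction.
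\end{proof}

Theorem \ref{mainreg} excludes some of the values which appear in Theorem \ref{mainhaus}, but it says nothing about the $\omega$-powers among them. We do not know whether regular spaces can take such intermediate values:

\begin{question}
Is it consistent that $2^{\aleph_1}<\lambda=\lambda^{\aleph_0}$, and that some regular space $X$ of size and weight at most $\lambda$ satisfies $\lambda<o(X)<\lambda^{\aleph_1}$?
\end{question}

Our last problem concerns the role of the Cohen reals in Section 2. The rest of the construction uses only cardinal arithmetic.

\begin{question}
Suppose $2^{\aleph_1}<\lambda=\lambda^{\aleph_0}\leq2^{\aleph_2}$ and $\lambda^{\aleph_1}>\lambda^{+\omega}$. Does it follow that $\lambda^{+\omega}\in{\rm Sp}_o(\lambda)$?
\end{question}

\end{document}
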